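# Random field Ising model in three and more dimensions: pinning of the interfaces

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification:* Primary 60K35; secondary 82C20, 82C44.

*Key words:* random field, Glauber dynamics, domain growth, pinning, metastability.

**Abstract.** We prove that the interfaces of the random field Ising model on $\mathbb Z^d$, $d\ge3$, are pinned by the disorder at positive temperature. The field is Gaussian, and the results hold at low temperature and weak disorder. Under the Glauber dynamics, a cube of side $L$ of one phase, surrounded by the other, survives up to time $\exp\{c(\log L)^{(d-1)/(d-2)}\}$, even when a uniform field of size $1/L$ acts against it. Thus an interface advances more slowly than any power of the time, and a macroscopic droplet does not move on any polynomial time scale. More generally, every assignment of phases to cubes of side $L$ is realized by a metastable state with this lifetime, for the Glauber and the Kawasaki dynamics alike. The states are selected by a variational principle, which replaces the geometric construction of a pinned surface. The logarithmic growth law predicted by Villain is stronger than our bound and remains open.

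## 1 Introduction

We consider a ferromagnetic spin system in a quenched random magnetic field, evolving under a reversible stochastic dynamics. We ask how fast one of its phases can invade the other.

In one dimension the effect of the field on the interfaces is already visible in equilibrium. For the random field Kac model, Cassandro, Orlandi, Picco and Vares [7] located the changes of phase. Orlandi and Picco [24] then computed the quenched cost of a magnetization profile. It consists of a surface tension for each change of phase and of a Brownian bulk term. The two terms have the same order, and the interfaces sit at extrema of the Brownian motion.

In higher dimension the balance is different. In a region of side $L$ the field contributes $L^{d/2}$ and an interface costs $L^{d-1}$, as observed by Imry and Ma [20]. Accordingly, order is destroyed in two dimensions [2] and persists in three or more [19], [5], [13], [12]. For $d\ge3$ the leading cost of a macroscopic droplet is proportional to its area, and nothing at this order prevents the droplet from shrinking.

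Without disorder a droplet is indeed expected to shrink by curvature and to disappear in a time of order $L^2$. This is the Lifshitz law [22]. It has been derived for Kac potentials in a scaling limit [11], and up to logarithms at zero temperature [6], [21].

Villain [28] and Grinstein and Fernandez [17] predicted in 1984 that a random field changes this picture, however weak it is. The interface should be pinned, and the size of the domains should grow only logarithmically in time. This prediction is the usual explanation of the failure of random field magnets to reach equilibrium. In simulations it is masked by a long regime of power law growth, see [10].

The rigorous results we know of are of two kinds. Pinning has been proved for effective interface models without thermal activation over the obstacles [14], [3]. For spin systems at positive temperature, the effect of rare regions on the relaxation has been analysed, see [8], and [15] for upper bounds in the uniqueness regime of the random field model. In the ordered phase, Huse and Fisher [18] argued that rare droplets of side $r$ have density $\exp(-cr^{d-2})$ and lifetime $\exp(cr^{d-1})$. One such droplet makes the mixing time large. It says nothing about the magnetization, since an interface might pass around it. To our knowledge, not even the Lifshitz exponent had been excluded for this model at positive temperature.

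In this paper we exclude every power law. We show that in a time $t$ a phase penetrates into the other by at most

$$\exp\{C(\log t)^{(d-2)/(d-1)}\}.$$

In three dimensions this is $\exp\{C\sqrt{\log t}\}$. The bound holds for every shape and orientation of the interface, and it persists under a small driving field. It follows from a static statement: each macroscopic profile is carried by a restricted ensemble, in the sense of Penrose and Lebowitz [25], from which no local reversible dynamics escapes quickly.

The main difficulty is to stop a closed surface everywhere at once. The natural approach, used in [14], is to hang the surface on strong obstacles. Here this would require control of the stiffness of a rough interface, in every direction and on every scale, and no such control is available. We avoid constructing the surface.

We use the droplets of Huse and Fisher as *traps*. A trap is empty in one phase and filled in the other. A correlation inequality shows that it is very unlikely to be half filled, whatever the spins around it. We then constrain a set of traps to stay empty, and choose this set so as to maximize the logarithm of the partition function plus a reward for each constrained trap. Releasing a trap forfeits the reward, and the total free energy to be gained is only of the order of the surface. So few traps are released. On the other hand, maximality forces every remaining constraint to be slack. The constrained measure is therefore almost stationary for the unconstrained dynamics. Finally, the traps are dense enough to determine the phase of the whole volume. The equilibrium estimates rest on the Peierls argument of Ding and Zhuang [13].

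We do not reach the logarithmic law, which should come from the collective action of typical fluctuations of the field. We also do not treat a quench from a disordered initial state, Kac potentials, or the full range of temperatures of [12].

Section 2 contains the definitions and the results. Section 3 gives the equilibrium estimates. The metastable states are built in Section 4, assuming that there are enough traps. This assumption is verified in Section 5, and the theorems are deduced in Section 6.

## 2 Model, notations and main results

### 2.1. The model

Let $d\ge3$, and let $h=(h_x)_{x\in\mathbb Z^d}$ be independent standard Gaussian variables, with law $\mathbb P$ and expectation $\mathbb E$. A *bond* is a pair of nearest neighbours. Paths and connectedness always refer to bonds.

Take a finite $\Lambda\subset\mathbb Z^d$, a boundary condition $\tau\in\{-1,+1\}^{\mathbb Z^d}$, a disorder strength $\theta>0$ and a uniform field $F$. A configuration $\sigma$ equal to $\tau$ outside $\Lambda$ has energy

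$$H_\Lambda^{\tau,F}(\sigma)=-\sum_{\text{bonds }\{x,y\}\text{ meeting }\Lambda}\sigma_x\sigma_y-\sum_{x\in\Lambda}(\theta h_x+F)\sigma_x. \tag{2.1}$$

The Gibbs measure at inverse temperature $\beta$ is $\mu_\Lambda^{\tau,F}=e^{-\beta H_\Lambda^{\tau,F}}/Z_\Lambda^{\tau,F}$. We omit $F$ when it is zero, and write $\tau=\pm$ for the constant boundary conditions.

By the FKG inequality these measures increase stochastically with $\tau$ and $h$, and $\mu_\Lambda^-$ increases with $\Lambda$ to a limit $\mu^-$. Set

$$q=\mathbb E[\mu^-(\sigma_0=+1)],\qquad m^*=1-2q. \tag{2.2}$$

The two phases have magnetization $\pm m^*$. By Theorem 1.1 of [13], there is $c=c(d)>0$ such that, for large $\beta$ and small $\theta$,

$$q\le 2\big(e^{-c\beta}+e^{-c/\theta^2}\big). \tag{2.3}$$

A *local dynamics* in $\Lambda$ is a continuous time Markov chain that is reversible for $\mu_\Lambda^{\tau,F}$, changes at most two spins in each jump, and has total jump rate at most $d|\Lambda|$. This includes the Metropolis and Kawasaki dynamics.

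In the *Glauber dynamics*, each spin is resampled at rate one from its conditional Gibbs law. It is defined in finite volume and on $\mathbb Z^d$. It is attractive: using common random numbers, one can couple its versions so that the trajectory is increasing in the initial condition, the boundary condition and $F$, see [23]. We write $\mathbf P$ and $\mathbf E$ for probability and expectation over the dynamics at fixed $h$.

### 2.2. Scales

- *Contours and tiles.* To a cube of side $n$ we associate the lengths

$$k(n)=\lceil(\log n)^3\rceil,\qquad b(n)=\lfloor n^{1/(10d)}\rfloor. \tag{2.4}$$

  The first separates small contours from large ones. The second is the side of the *tiles*, a fixed family of $N=\lfloor n/b\rfloor^d$ disjoint subcubes.

- *Traps.* For domains of side $L$, the size of the traps and the barrier are

$$r=\Big\lfloor\Big(\frac{\theta^2\log L}{100d^2}\Big)^{1/(d-2)}\Big\rfloor,\qquad \Delta=\tfrac25\,\beta r^{d-1}. \tag{2.5}$$

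- *Time.* With $c_0=\frac1{10}(100d^2)^{-(d-1)/(d-2)}$, put

$$t_L=\exp\big\{c_0\,\beta\,(\theta^2\log L)^{(d-1)/(d-2)}\big\}. \tag{2.6}$$

  For large $L$ we have $t_L\le e^{\Delta/3}$. Moreover $\Delta/\log L\to\infty$.

### 2.3. Basic notations

- *Magnetization.* For finite $B$, $V_B(\sigma)$ is the number of plus spins in $B$, and $m_B(\sigma)=2V_B(\sigma)/|B|-1$. We put $h(B)=\sum_{x\in B}h_x$.

- *Boundaries.* The set of bonds with exactly one end in $A$ is $\partial A$. For finite $A$, the isoperimetric inequality reads

$$|\partial A|\ge 2d\,|A|^{1-1/d}. \tag{2.7}$$

  A finite set is *simple* if both it and its complement are connected.

- *Shells.* Given $k$ and a cube $B$, the *core* $B^\circ$ is the set of sites at $\ell^\infty$ distance greater than $k$ from $B^c$. The *rim* of $B$ is the set of its sites adjacent to $B^c$. We denote by $S^-(B)$ the event that no path of plus spins in $B$ joins the core to the rim. The event $S^+(B)$ is defined with the signs exchanged. Both depend only on the spins in $B$.

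### 2.4. The main results

In the three statements below, $\beta_0$ and $\theta_0$ are positive constants depending only on $d$. We fix $\beta\ge\beta_0$, $0<\theta\le\theta_0$ and $\delta>0$, and take $L\ge L_0(d,\beta,\theta,\delta)$.

**Theorem 2.1.** *Let $\Lambda$ be a cube which is the disjoint union of $M\le\sqrt L$ cubes $\Lambda_1,\dots,\Lambda_M$ of side $L$. There is a set $\Omega_L$ of fields, with $\mathbb P[\Omega_L]\ge1-L^{-2}$, on which the following holds.*

*For all signs $s_1,\dots,s_M\in\{-1,+1\}$, every $\tau$ and every $|F|\le1/L$, there is a nonempty set $\mathcal K$ of configurations such that every local dynamics started from $\mu_\Lambda^{\tau,F}(\,\cdot\mid\mathcal K)$ satisfies*

$$\mathbf P\Big[\sigma(t)\in\mathcal K\ \text{ and }\ \max_{z\le M}\big|m_{\Lambda_z}(\sigma(t))-s_zm^*\big|\le\delta\ \text{ for all }t\le t_L\Big]\ge1-\frac1{t_L}.$$

For the Glauber dynamics the initial condition need not be prepared.

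**Theorem 2.2.** *Let $\Lambda$ be a cube of side $L$, and let $h\in\Omega_L$, the set given by Theorem 2.1 with $M=1$. Start the Glauber dynamics, with uniform field $F\le1/L$, from any configuration equal to $-1$ on $\Lambda$. The spins outside $\Lambda$ may either evolve or be held equal to $+1$. Then*

$$\mathbf P\Big[\,m_\Lambda(\sigma(t))\le-m^*+\delta\ \text{ for all }t\le t_L\Big]\ge1-\frac1{t_L}.$$

Let $R(t)$ be the least integer $L$ with $t_L\ge t$. Then

$$\log R(t)\sim\theta^{-2}\Big(\frac{\log t}{c_0\beta}\Big)^{(d-2)/(d-1)},$$

so that $R(t)=t^{o(1)}$.

**Corollary 2.3.** *Consider the Glauber dynamics on $\mathbb Z^d$.*

*(i) Let $t$ be large and $F\le1/R(t)$. If the initial configuration equals $-1$ within $\ell^\infty$ distance $R(t)$ of $x$, then $\mathbb E\mathbf E[\sigma_x(t)]\le-m^*+2\delta$.*

*(ii) Let $F=0$ and $U\subset\mathbb R^d$. Start from the configuration equal to $-1$ on $nU$ and to $+1$ elsewhere. For every $\alpha>0$,*

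$$\lim_{n\to\infty}\mathbb E\mathbf E\big[\sigma_{\lfloor nu\rfloor}(n^\alpha)\big]=\begin{cases}-m^*&\text{if $u$ is interior to }U,\\ +m^*&\text{if $u$ is interior to }U^c.\end{cases}$$

**Remark 2.4.** The case $\alpha=2$ of (ii) shows that there is no motion by curvature. Part (i) shows that the mobility of the interface vanishes to all orders. Indeed, in a field $F=1/L$ it covers a distance of at most $L$ in a time $t_L$, so its mean speed over this time is smaller than any power of $F$.

**Remark 2.5.** The predictions of [28], [17] correspond to $\log t_L$ of order $L$. We do not expect (2.6) to be optimal.

### 2.5. Choice of the parameters

The letter $C$ denotes constants depending only on $d$. Put $a=1/(200d)$. Fix $0<\eta\le a/20$ so small that

$$(1-\eta)\,2d\,(v-3\eta)^{1-1/d}\ge2d\,v^{1-1/d}-\tfrac1{200}\qquad\text{for all }v\in[\tfrac13,1]. \tag{2.8}$$

Let $C_1,C_2$ be the constants in the proof of Lemma 3.1, which depend only on $d$. Using (2.3), choose $\beta_0\ge1$ and $\theta_0\le1$ so that, for $\beta\ge\beta_0$ and $\theta\le\theta_0$,

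$$q\le\eta,\qquad C_1\theta+C_2/\beta\le2\eta. \tag{2.9}$$

The meaning of "large" for $n$ or $L$ may depend on all fixed parameters.

## 3 The contour representation and basic estimates

Throughout this section $Q\subset\Lambda$ are two cubes, $Q$ has side $n$, and $k=k(n)$, $b=b(n)$. The boundary condition outside $\Lambda$ is $-1$. All estimates are uniform in $\Lambda$.

Let $D$ be a connected component of $\{x:\sigma_x=+1\}$. The finite components of $D^c$ are simple sets, and so is the union of $D$ with all of them. We call the boundaries of these simple sets, for all $D$, the *contours* of $\sigma$. We write $I(\gamma)$ for the simple set bounded by $\gamma$.

The contours partition the bonds with unequal spins. A spin is $+1$ exactly when its site lies in an odd number of the sets $I(\gamma)$. These sets are pairwise nested or disjoint, because any other plus component lies in a single component of $D^c$.

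A contour is *large* if it has at least $k$ bonds. Let $\Gamma(\sigma)$ be the family of large contours with $I(\gamma)\cap Q\ne\emptyset$, and let $|\Gamma|$ be their total number of bonds. Let $A(\Gamma)$ be the set of sites lying in an odd number of the $I(\gamma)$, $\gamma\in\Gamma$. Then

$$\partial A(\Gamma)=\bigcup_{\gamma\in\Gamma}\gamma,\qquad \mathbf 1_{A(\Gamma)}=\sum_{\gamma\in\Gamma}\pm\mathbf 1_{I(\gamma)}, \tag{3.1}$$

where the sign alternates with the depth of nesting.

We use two published results.

**(A)** (Chalker [9]; Fisher, Fröhlich and Spencer [16]; see also [4], Chapter 7, and [13].) For $d\ge3$,

$$\mathbb E\Big[\sup\big\{|h(I)|/|\partial I|:\ I\text{ simple},\ 0\in I\big\}\Big]<\infty.$$

**(B)** (Talagrand's comparison theorem [26]; see [27], Sections 8.5 and 8.6.) Let $\mathcal T$ be a finite family of finite subsets of $\mathbb Z^d$, containing $\emptyset$. Suppose that $X_\emptyset=0$ and that

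$$\mathbb P[|X_A-X_{A'}|>u]\le2\exp\{-u^2/(2K^2|A\triangle A'|)\}$$

for all $u>0$ and all distinct $A,A'\in\mathcal T$. Then for every $u>0$, with probability at least $1-2e^{-u^2}$,

$$\max_{A\in\mathcal T}|X_A|\le CK\Big(\mathbb E\max_{A\in\mathcal T}|h(A)|+u\max_{A\in\mathcal T}|A|^{1/2}\Big).$$

The first lemma is the argument of [13], applied to many contours at once.

**Lemma 3.1.** *For large $n$, with $\mathbb P$-probability at least $1-n^{-10}$,*

$$\mu_\Lambda^-(|\Gamma|\ge P)\le2e^{-2\beta(1-\eta)P}\qquad\text{for all }P\ge k. \tag{3.2}$$

*Proof.* For $A\subset\Lambda$, let $h^A$ be the field with its signs reversed on $A$, and put

$$X_A=\log Z_\Lambda^-[h^A]-\log Z_\Lambda^-[h].$$

Suppose that $\Gamma(\sigma)=\Gamma$. Reversing both $\sigma$ and $h$ on $A(\Gamma)$ lowers the energy by exactly $2|\Gamma|$. This map is injective in $\sigma$, so

$$\mu_\Lambda^-(\Gamma(\sigma)=\Gamma)\le\exp\{-2\beta|\Gamma|+X_{A(\Gamma)}\}. \tag{3.3}$$

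Fix the field outside $A\triangle A'$. Then $X_A-X_{A'}$ is an odd function of the remaining variables, with partial derivatives bounded by $2\beta\theta$. By Gaussian concentration, the hypothesis of (B) holds with $K=2\beta\theta$.

For $x\in Q$, let $\rho_x$ be the maximum of $|h(I)|/|\partial I|$ over the simple sets $I\subset\Lambda$ with $x\in I$ and $|\partial I|\ge k$. By (A), $\mathbb E\rho_x\le C$. By (2.7), $|I|\le|\partial I|^{3/2}$, so $\rho_x$ is a Lipschitz function of $h$ with constant $k^{-1/4}$. Gaussian concentration gives

$$\mathbb E\max_{x\in Q}\rho_x\le C+Ck^{-1/4}\sqrt{\log n}\le C.$$

Let $\mathcal T_P$ be the family of the sets $A(\Gamma)$ with $|\Gamma|\le P$. By (3.1) and (2.7), each $A\in\mathcal T_P$ satisfies $|h(A)|\le P\max_x\rho_x$ and $|A|\le P^{3/2}$. Apply (B) with $u=P^{1/4}$, for $P=2^jk$ and all $j\ge0$. The exceptional probabilities $2e^{-\sqrt P}$ add up to at most $n^{-10}$. Outside these exceptional events,

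$$X_{A(\Gamma)}\le C_1\beta\theta|\Gamma|\qquad\text{for all }\Gamma.$$

The number of simple sets with $j$ boundary bonds that contain a given site is at most $e^{(C_2-1)j}$ for some $C_2=C_2(d)$, see [13]. Hence

$$\sum_\Gamma e^{-C_2|\Gamma|}\le\exp\Big\{n^d\sum_{j\ge k}e^{-j}\Big\}\le2.$$

Sum (3.3) over $|\Gamma|\ge P$ and use (2.9). ∎

Call a cube $B\subset Q$ *pure* if no bond of $\Gamma$ has both ends in $B$. A pure cube is either contained in $A(\Gamma)$ or disjoint from it. We say that it has *type* $+$ in the first case and type $-$ in the second.

**Lemma 3.2.** *(i) If $B$ is pure of type $s$, then $S^s(B)$ occurs.*

*(ii) Let $f$ be an increasing function of the spins in $B^\circ$. For every $\tau$,*

$$\mu_B^\tau\big((f-\mu_B^-(f))\,\mathbf 1_{S^-(B)}\big)\le0.$$

*The same holds with $+$ in place of $-$ when $f$ is decreasing.*

*Proof.* (i) A site of $B$ with spin $-s$ lies in $I(\gamma)$ for some contour $\gamma$ that is not large. A path of equal spins cannot cross $\gamma$, and $I(\gamma)$ has diameter less than $k$. So no path of spins $-s$ joins the core to the rim.

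(ii) Let $D$ be the set of sites joined to the rim by a path of plus spins in $B$. Let $D'$ be the union of $D$, its neighbours in $B$, and the rim. Conditioning on $D$ fixes the spins in $D'$ and no others, and the spins in $D'\setminus D$ are $-1$. The conditional law on $B\setminus D$ is therefore $\mu^-_{B\setminus D'}$, which is dominated by $\mu_B^-$. The event $S^-(B)$ says that $B^\circ\subset B\setminus D$, and the claim follows. ∎

Let $N_+$ be the number of tiles of $Q$ that are pure of type $+$.

**Lemma 3.3.** *Fix $\varepsilon>0$. For large $n$, with $\mathbb P$-probability at least $1-n^{-10}$, the inequalities*

$$(q-\varepsilon)n^d\le V_Q\le(q+\varepsilon)n^d+b^d\,(N_++|\Gamma|) \tag{3.4}$$

*hold outside an event of $\mu_\Lambda^-$-probability at most $\exp\{-n^{d-1/5}\}$.*

*Proof.* For the tiles $B_1,\dots,B_N$, put

$$f_i=b^{-d}V_{B_i^\circ},\qquad p_i=\mu^-_{B_i}(f_i).$$

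The $p_i$ are independent and identically distributed in $[0,1]$. Their mean tends to $q$, since $k\to\infty$ and $k/b\to0$. Also $N\ge n^{d-1/10}/2$. By Hoeffding's inequality we may assume that $|\sum_ip_i-Nq|\le\varepsilon N/4$.

Suppose that $g_i\in[-1,1]$ depends only on the spins in $B_i$, and that $\mu^\tau_{B_i}(g_i)\le0$ for every $\tau$. Integrating out one tile at a time gives $\mu_\Lambda^-(e^{u\sum g_i})\le e^{Nu^2/2}$ for $u\ge0$. Hence

$$\mu_\Lambda^-\Big(\sum_ig_i>\varepsilon N/4\Big)\le e^{-\varepsilon^2N/32}. \tag{3.5}$$

For the lower bound in (3.4), take $g_i=p_i-f_i$. This is allowed by monotonicity.

For the upper bound, take $g_i=(f_i-p_i)\mathbf 1_{S^-(B_i)}$, which is allowed by Lemma 3.2(ii). At most $|\Gamma|$ tiles are not pure, and $o(n^d)$ sites lie outside the cores. By Lemma 3.2(i),

$$V_Q\le o(n^d)+b^d\Big(N_++|\Gamma|+\sum_ig_i+\sum_ip_i\Big).$$

Both bounds now follow from (3.5). ∎

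**Corollary 3.4.** *For large $n$, with $\mathbb P$-probability at least $1-2n^{-10}$,*

$$\mu_\Lambda^-(V_Q\ge vn^d)\le\exp\Big\{-2\beta n^{d-1}\Big(2d\,v^{1-1/d}-\tfrac1{100}\Big)\Big\}\qquad\text{for all }v\in[\tfrac13,1]. \tag{3.6}$$

*Proof.* Put $P=2d(v-3\eta)^{1-1/d}n^{d-1}$. If $|\Gamma|<P$, then (2.7) gives

$$b^dN_+\le|A(\Gamma)|<(v-3\eta)n^d,$$

and also $b^d|\Gamma|\le\eta n^d$. As $q\le\eta$, (3.4) with $\varepsilon=\eta$ then implies $V_Q<vn^d$. The probability in (3.6) is therefore at most

$$2e^{-2\beta(1-\eta)P}+\exp\{-n^{d-1/5}\}.$$

We conclude by (2.8). ∎

## 4 Finite volume estimates

In this section $k=k(L)$ and $b=b(L)$, and $r,\Delta$ are given by (2.5). A *cell* is a cube $W$ of side $r+2k$, so that its core $W^\circ$ has side $r$. In a given configuration, the cell is

- *empty* if $V_{W^\circ}\le r^d/2$, and *filled* otherwise;
- *critical* if $|V_{W^\circ}-r^d/2|\le2$.

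**Definition 4.1.** *A cell $W$ is a* trap *if*

$$\mu^\tau_{W^\circ}(W\text{ is critical})\le e^{-2\Delta}\qquad\text{for every }\tau, \tag{4.1}$$

$$\mu^-_W(W\text{ is filled})\le e^{-\Delta},\qquad \mu^+_W(W\text{ is empty})\le e^{-\Delta}. \tag{4.2}$$

Being a trap depends only on the field in $W$.

**Definition 4.2.** *A cube of side $L$ is* good *if the following hold both for $h$ and for $-h$:*

- *the conclusions of Lemmas 3.1 and 3.3 are valid, with $Q$ and $\Lambda$ both equal to this cube and $\varepsilon=\delta/4$;*
- *each of its tiles contains a trap.*

The main result of the section is deterministic.

**Proposition 4.3.** *Let $\Lambda,s_z,\tau,F$ be as in Theorem 2.1, and write $\nu=\mu_\Lambda^{\tau,F}$. Suppose that every $\Lambda_z$ is good. Then there are sets of configurations $\mathcal S\subset\mathcal K$ with*

$$\nu(\mathcal S\mid\mathcal K)\le3|\Lambda|e^{-\Delta} \tag{4.3}$$

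*such that every $\sigma\in\mathcal K\setminus\mathcal S$ has the following two properties.*

1. *$|m_{\Lambda_z}(\sigma)-s_zm^*|\le\delta$ for all $z$.*
2. *Every configuration differing from $\sigma$ in at most two sites of $\Lambda$ belongs to $\mathcal K$.*

The proof uses two lemmas. The first is the variational principle.

**Lemma 4.4 (selection of the constraints).** *Let $\nu$ be a probability measure, and let $E_i$, $\mathcal C_i$ be events indexed by a finite set $\mathcal I$. For $J\subset\mathcal I$, put $\mathcal K_J=\bigcap_{i\in J}E_i$. Suppose that $\nu(\mathcal K_{\mathcal I})\ge e^{-\Phi}$ and that*

$$\nu(\mathcal C_i\mid\mathcal K_J)\le p\qquad\text{whenever }i\notin J. \tag{4.4}$$

*Then there is $J\subset\mathcal I$ such that*

$$|\mathcal I\setminus J|\le\Phi/\Delta,\qquad \nu(\mathcal C_i\mid\mathcal K_J)\le pe^{\Delta}\quad\text{for all }i\in J.$$

*Proof.* Choose $J$ maximizing $\nu(\mathcal K_J)e^{\Delta|J|}$. Comparison with $\mathcal I$ gives

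$$e^{\Delta|J|}\ge\nu(\mathcal K_J)e^{\Delta|J|}\ge e^{-\Phi+\Delta|\mathcal I|},$$

which is the first claim. For $i\in J$, comparison with $J\setminus\{i\}$ gives $\nu(\mathcal K_{J\setminus\{i\}})\le e^\Delta\nu(\mathcal K_J)$. By (4.4),

$$\nu(\mathcal C_i\cap\mathcal K_J)\le\nu(\mathcal C_i\cap\mathcal K_{J\setminus\{i\}})\le p\,\nu(\mathcal K_{J\setminus\{i\}})\le pe^\Delta\nu(\mathcal K_J).\qquad∎$$

The second lemma says that the state of the traps determines the phase.

**Lemma 4.5.** *Let $Q$ be a good cube of side $L$. Choose one trap in each of its tiles, and let $O(\sigma)$ be the number of chosen traps that are filled. Then*

$$\mu_Q^-(O=0)\ge\tfrac12, \tag{4.5}$$

$$\mu_Q^-\big(|m_Q+m^*|>\delta,\ O\le L^{d-1/3}\big)\le\exp\{-\tfrac12L^{d-1/3}\}. \tag{4.6}$$

*Proof.* Let $W_1,\dots,W_N$ be the chosen traps. If $\Gamma=\emptyset$, then all the events $S^-(W_i)$ occur, by Lemma 3.2(i). By Lemma 3.2(ii) and (4.2), the probability that $S^-(W_i)$ occurs and $W_i$ is filled is at most $e^{-\Delta}$. A nonempty $\Gamma$ has $|\Gamma|\ge k$, so (3.2) gives

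$$\mu_Q^-(O>0)\le2e^{-\beta k}+Ne^{-\Delta}\le\tfrac12.$$

This is (4.5).

Let $Y$ be the number of $i$ such that $S^+(W_i)$ occurs and $W_i$ is empty. In a tile of type $+$, the trap is either filled or counted by $Y$. Hence

$$N_+\le O+Y.$$

Given the spins outside $W_i$, the index $i$ is counted by $Y$ with probability at most $e^{-\Delta}$, again by Lemma 3.2(ii) and (4.2). Integrating out one trap at a time, we obtain

$$\mu_Q^-(e^Y)\le(1+2e^{-\Delta})^N\le2.$$

Put $P=L^{d-1/3}$. By the last bound and (3.2), each of the events $\{Y>P\}$ and $\{|\Gamma|>P\}$ has probability at most $2e^{-P}$. If neither occurs and $O\le P$, then

$$b^d(N_++|\Gamma|)\le3L^{1/10}P\le\delta L^d/4.$$

In that case (3.4) implies $|V_Q/L^d-q|\le\delta/2$, that is, $|m_Q+m^*|\le\delta$. Adding the three exceptional probabilities gives (4.6). ∎

**Proof of Proposition 4.3.** In each cube $\Lambda_z$ with $s_z=-1$, choose one trap in every tile. In each cube with $s_z=+1$, choose in every tile one trap for the field $-h$; for these traps, the word "empty" refers to the configuration $-\sigma$. By the symmetry $(h,\sigma)\mapsto(-h,-\sigma)$, (4.1) holds for all the chosen traps, and Lemma 4.5 holds in every cube with the appropriate signs.

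Let $\mathcal I$ index all these traps. Let $E_i$ be the event that the trap $i$ is empty, and $\mathcal C_i$ the event that it is critical.

*The available free energy.* We compare $\nu$ with the product measure

$$\pi=\bigotimes_{z\le M}\mu_{\Lambda_z}^{s_z}.$$

The two Hamiltonians differ only through the uniform field and the bonds in the sets $\partial\Lambda_z$. Their difference is at most $(4d+1)ML^{d-1}$ in absolute value. Therefore

$$e^{-\Phi_0}\pi\le\nu\le e^{\Phi_0}\pi,\qquad \Phi_0=2\beta(4d+1)L^{d-1/2}. \tag{4.7}$$

By (4.5),

$$\nu(\mathcal K_{\mathcal I})\ge e^{-\Phi_0}2^{-M}\ge e^{-2\Phi_0}.$$

*The selection.* If $i\notin J$, the event $\mathcal K_J$ depends only on the spins outside the core of the trap $i$. The uniform field changes the conditional probabilities in this core by a factor of at most $e^{2\beta r^d/L}\le2$. So (4.1) gives (4.4) with $p=2e^{-2\Delta}$.

Let $J$ be given by Lemma 4.4 with $\Phi=2\Phi_0$, and set $\mathcal K=\mathcal K_J$. Then

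$$|\mathcal I\setminus J|\le2\Phi_0/\Delta\le L^{d-1/3},\qquad \nu(\mathcal C_i\mid\mathcal K)\le2e^{-\Delta}\quad(i\in J). \tag{4.8}$$

*The profile.* Since $\mathcal K\supset\mathcal K_{\mathcal I}$, (4.7) gives $\nu(\,\cdot\mid\mathcal K)\le e^{3\Phi_0}\pi$. On $\mathcal K$, at most $L^{d-1/3}$ traps are not empty, by (4.8). Applying (4.6) in each cube, we get

$$\nu\Big(\max_z|m_{\Lambda_z}-s_zm^*|>\delta\ \Big|\ \mathcal K\Big)\le M\exp\{3\Phi_0-\tfrac12L^{d-1/3}\}\le e^{-L}. \tag{4.9}$$

Let $\mathcal S$ consist of the configurations of $\mathcal K$ that belong to the event in (4.9) or to some $\mathcal C_i$ with $i\in J$. Then (4.3) follows from (4.8) and (4.9), and property 1 is immediate. Property 2 holds because an empty trap that is not critical stays empty when two spins are changed. ∎

## 5 Probability estimates

It remains to show that traps are frequent. A trap is produced by a fluctuation that raises the field in the core by about $1/r$. We tune it so that, in the minus phase, a plus droplet filling the core is locally stable but has higher free energy than the empty core. The order of the cost, $r^{d-2}$, is the one found in [18].

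**Proposition 5.1.** *For large $L$, a given cell is a trap with $\mathbb P$-probability at least $L^{-1/20}$.*

*Proof.* Let $W$ be the cell and $Q=W^\circ$ its core, and write $V=V_Q$. Put

$$\lambda=2d-\tfrac14,\qquad \mathcal E=2\beta r^{d-1}=5\Delta,\qquad \psi(v)=2d\,v^{1-1/d}-\lambda v.$$

The function $\psi$ is concave, and

$$\psi(1)=\tfrac14,\qquad \psi(\tfrac12)=d(2^{1/d}-1)+\tfrac18\ge\log2+\tfrac18>0.81. \tag{5.1}$$

Let $g$ have law $\mathbb P$, and consider the shifted field

$$h=g+\frac{\lambda}{\theta r}\mathbf 1_Q. \tag{5.2}$$

We write $\bar\mu$ and $\bar Z$ for the measures and partition functions in the field $g$. The measures in the field $h$ are obtained from $\bar\mu$ by inserting the weight $\exp\{\mathcal E\lambda V/r^d\}$ and normalizing. Let $\mathcal U=\{V\ge(1-a)r^d\}$.

*Step 1: conditions on $g$.* Consider the following three properties.

(a) The bound (3.6), with $n=r$, holds for $\bar\mu_W^-$. Its image under a global spin flip holds for $\bar\mu_W^+$.

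(b) $\bar\mu_Q^+(\mathcal U)\ge1/2$.

(c) $\bar Z_Q^+\ge\bar Z_Q^-$.

By Corollary 3.4, the probability of (a) tends to one. The expected fraction of minus spins under $\bar\mu^+_Q$ is at most $q\le a/20$, so two applications of Markov's inequality show that (b) has probability at least $9/10$. By the symmetry $g\mapsto-g$, (c) has probability at least $1/2$. So the three hold together with probability at least $1/3$. We show that they make $W$ a trap for the field (5.2).

*Step 2: proof of (4.2).* By monotonicity in the field and (a),

$$\mu_W^+(V\le r^d/2)\le\bar\mu_W^+(V\le r^d/2)\le e^{-\mathcal E}.$$

For the other bound, note that the inserted weight is at least one, and that $\psi\ge1/4$ on $[\frac12,1]$ by (5.1) and concavity. For $j>r^d/2$, (a) therefore gives

$$\mu_W^-(V=j)\le e^{\mathcal E\lambda j/r^d}\,\bar\mu_W^-(V\ge j)\le e^{-\mathcal E(\psi(j/r^d)-0.01)}\le e^{-0.24\,\mathcal E}.$$

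The sum over $j$ is at most $e^{-\mathcal E/5}=e^{-\Delta}$.

*Step 3: reduction of (4.1) to the minus boundary condition.* The interaction is ferromagnetic. So for every $\tau$ and all $\sigma,\sigma'\in\{-1,+1\}^Q$,

$$\mu_Q^\tau(\sigma)\,\mu_Q^-(\sigma')\le\mu_Q^\tau(\sigma\vee\sigma')\,\mu_Q^-(\sigma\wedge\sigma').$$

The four functions theorem [1] states that such an inequality extends from configurations to sets. That is, for any two sets $\mathcal C$ and $\mathcal U$,

$$\mu_Q^\tau(\mathcal C)\,\mu_Q^-(\mathcal U)\le\mu_Q^\tau(\mathcal C\vee\mathcal U)\,\mu_Q^-(\mathcal C\wedge\mathcal U),$$

where $\mathcal C\wedge\mathcal U=\{\sigma\wedge\sigma':\sigma\in\mathcal C,\ \sigma'\in\mathcal U\}$, and similarly for $\vee$.

Let $\mathcal C$ be the event that $W$ is critical. For large $r$,

$$\mathcal C\wedge\mathcal U\subset\mathcal G:=\big\{(\tfrac12-2a)r^d\le V\le(\tfrac12+a)r^d\big\}.$$

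Hence, for every $\tau$,

$$\mu_Q^\tau(\mathcal C)\le\frac{\mu_Q^-(\mathcal G)}{\mu_Q^-(\mathcal U)}\le\frac{e^{\mathcal E\lambda(1/2+a)}\,\bar\mu_Q^-(\mathcal G)}{e^{\mathcal E\lambda(1-a)}\,\bar\mu_Q^-(\mathcal U)}. \tag{5.3}$$

*Step 4: proof of (4.1).* The measure $\bar\mu_Q^-$ is dominated by $\bar\mu_W^-$, so (a) applies to it with $v=\frac12-2a$. The derivative of $2d\,v^{1-1/d}$ is at most $4d$ on $[\frac13,1]$, and $\lambda\le2d$. By (5.1), the numerator of the last fraction in (5.3) is at most

$$\exp\{-\mathcal E(\psi(\tfrac12)-10da-0.01)\}\le e^{-0.75\,\mathcal E}.$$

Changing the boundary condition of $Q$ from $+$ to $-$ raises the energy by at most $4dr^{d-1}$. By (b) and (c),

$$\bar\mu_Q^-(\mathcal U)\ge e^{-2d\mathcal E}\,\frac{\bar Z_Q^+}{\bar Z_Q^-}\,\bar\mu_Q^+(\mathcal U)\ge\tfrac12e^{-2d\mathcal E}.$$

The denominator is therefore at least $\frac12\exp\{-\mathcal E(\frac14+2da)\}=\frac12e^{-0.26\,\mathcal E}$. We obtain

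$$\mu_Q^\tau(\mathcal C)\le2e^{-0.49\,\mathcal E}\le e^{-2\Delta}.$$

*Step 5: the cost of the shift.* The law of the field (5.2) has a density with respect to $\mathbb P$. By (2.5), its second moment is

$$\exp\{\lambda^2r^{d-2}/\theta^2\}\le L^{1/25}.$$

Under this law, $W$ is a trap with probability at least $1/3$. By the Cauchy–Schwarz inequality,

$$\mathbb P[W\text{ is a trap}]\ge\tfrac19L^{-1/25}\ge L^{-1/20}.\qquad∎$$

**Corollary 5.2.** *For large $L$, a given cube of side $L$ is good with $\mathbb P$-probability at least $1-6L^{-10}$.*

*Proof.* A tile has volume of order $L^{1/10}$, and the volume of a cell is bounded by a power of $\log L$. So each tile contains at least $L^{1/11}$ disjoint cells, and these are traps independently of each other. By Proposition 5.1, the probability that some tile contains no trap is at most

$$L^d\exp\{-L^{1/11-1/20}\}\le L^{-10}.$$

Add the exceptional probabilities of Lemmas 3.1 and 3.3, and repeat for the field $-h$. ∎

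## 6 Proof of Theorems 2.1 and 2.2

### 6.1. Proof of Theorem 2.1

Let $\Omega_L$ be the event that all the cubes $\Lambda_z$ are good. By Corollary 5.2,

$$\mathbb P[\Omega_L]\ge1-6ML^{-10}\ge1-L^{-2}.$$

On $\Omega_L$, take the sets $\mathcal S\subset\mathcal K$ of Proposition 4.3.

Given a local dynamics, suppress the jumps that leave $\mathcal K$. The resulting chain is reversible for $\nu(\,\cdot\mid\mathcal K)$, and we start it from this measure. By stationarity, the expected number of its jumps into $\mathcal S$ during $[0,t]$ equals the expected number of its jumps out of $\mathcal S$. This number is at most $t\,d|\Lambda|\,\nu(\mathcal S\mid\mathcal K)$. By (4.3), the chain visits $\mathcal S$ before time $t_L$ with probability at most

$$(1+t_L\,d|\Lambda|)\,3|\Lambda|e^{-\Delta}\le\frac1{t_L}.$$

Here we used $t_L\le e^{\Delta/3}$, $|\Lambda|\le L^{d+1}$ and $\Delta/\log L\to\infty$.

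By property 2 of Proposition 4.3, no jump from $\mathcal K\setminus\mathcal S$ has been suppressed. The two chains can therefore be coupled so that they agree until the first visit to $\mathcal S$. Until that time, property 1 gives the required magnetizations. ∎

### 6.2. Proof of Theorem 2.2

Apply Theorem 2.1 with $M=1$, $s_1=-1$, $\tau=+$ and uniform field $1/L$. Let $\sigma'(t)$ be the Glauber dynamics in $\Lambda$ with these parameters, started from $\nu(\,\cdot\mid\mathcal K)$.

The process in Theorem 2.2 starts from $-1$ on $\Lambda$. Its uniform field is at most $1/L$, and its spins outside $\Lambda$ are at most $+1$. By attractivity, it can be coupled to $\sigma'$ so that $\sigma(t)\le\sigma'(t)$ for all $t$. The bound on $m_\Lambda(\sigma'(t))$ given by Theorem 2.1 concludes the proof. ∎

### 6.3. Proof of Corollary 2.3

(i) Let $L=R(t)$, and let $\Lambda$ be a cube of side $L$. Let $\sigma''$ be the Glauber dynamics in $\Lambda$ with boundary condition $+$ and uniform field $1/L$, started from $-1$ on $\Lambda$.

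For each $y\in\Lambda$, the cube $\Lambda+x-y$ lies within distance $L$ of $x$. By attractivity and the translation invariance of $\mathbb P$,

$$\mathbb E\mathbf E[\sigma_x(t)]\le\mathbb E\mathbf E[\sigma''_y(t)].$$

Average over $y$ and apply Theorem 2.2. This gives

$$\mathbb E\mathbf E[\sigma_x(t)]\le-m^*+\delta+2/t_L+2L^{-2}\le-m^*+2\delta.$$

(ii) Let $u$ be interior to $U$, and put $x=\lfloor nu\rfloor$. Since $R(n^\alpha)=o(n)$, part (i) applies for large $n$. As $\delta$ is arbitrary, the upper limit is at most $-m^*$.

For the lower limit, fix a cube $B$ centred at the origin. The process dominates the Glauber dynamics in $x+B$ with minus boundary and initial conditions. The law of this finite chain converges to $\mu^-_{x+B}$ as time tends to infinity. By translation invariance and bounded convergence, the lower limit is at least $\mathbb E[\mu_B^-(\sigma_0)]$. This quantity tends to $-m^*$ as $B\uparrow\mathbb Z^d$.

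The case where $u$ is interior to $U^c$ follows by symmetry. ∎
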